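\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\gm}{\mathrm g}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{\sc Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{notation*}{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Ricci flow and positive sectional curvature]{Ricci flow takes positive sectional curvature out of every convex condition stronger than positive scalar curvature}
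\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On $S^4$, $\C P^2$, and all compact rank one symmetric spaces of higher dimension, we find metrics with positive sectional curvature whose Ricci flows develop Ricci curvatures that are arbitrarily negative relative to the scalar curvature. The convex hull of the curvature operators reached from positive sectional curvature is the whole half-space of positive scalar curvature. The metrics are modeled on Cheeger deformations of $\R^4$ along Killing fields close to the Hopf field.
\end{abstract}

\maketitle

\section{Introduction}

Applications of the Ricci flow $\frac{\partial}{\partial t}\gm(t)=-2\Ric_{\gm(t)}$ usually begin with a pointwise estimate that confines the curvature operator of $\gm(t)$ to a convex set. Positive scalar curvature ($\scal>0$) is preserved in all dimensions, and positive sectional curvature ($\sec>0$) is preserved in dimensions $n\leq3$, by Hamilton~\cite{Ham82}. Bettiol and Krishnan~\cite{BK2} proved that $\sec>0$ can be lost on $S^4$ and $\C P^2$. Their argument produces only slightly negative curvatures, which leaves room for a weaker estimate, such as $\Ric>0$ or $\Ric\geq-\Gamma\scal$, to hold along every flow that starts with $\sec>0$. We show that no convex estimate holds beyond $\scal>0$.

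For a closed manifold $M^n$, let $\mathcal R(M)$ be the set of algebraic curvature operators on $\R^n$ that occur, at some point and time and in some orthonormal frame, along a Ricci flow on $M$ whose initial metric has $\sec>0$.

\begin{mainthm}\label{thmA}
Let $M$ be one of $S^n$, $\R P^n$, $\C P^m$, $\mathbb H P^m$, or $\mathrm{Ca}P^2$, with $\dim M\geq4$.
\begin{enumerate}[\rm (i)]
\item For every $\Gamma>0$, some smooth metric with $\sec>0$ on $M$ evolves under the Ricci flow to a metric whose Ricci tensor has, at some point, an eigenvalue smaller than $-\Gamma\scal<0$ and an eigenvalue larger than $\Gamma\scal$.
\item The convex hull of $\mathcal R(M)$ is the open half-space $\{\scal>0\}$.
\end{enumerate}
\end{mainthm}

By Hamilton's results, both the half-space and the range of dimensions are optimal. Among the conditions that can be lost starting from $\sec>0$ are therefore $\Ric>0$, and $k$-positivity of the Ricci tensor for every $k<n$. After rescaling, (i) also shows that $\sec>0$ implies no estimate $\Ric\geq-\phi(\scal)$ of Hamilton--Ivey type, for any function $\phi$ independent of the initial metric.

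Before \cite{BK2}, homogeneous metrics on flag manifolds were known to lose $\sec>0$, and in some cases $\Ric>0$, see \cite{BW,CW,AN}; and M\'aximo~\cite{Max} had shown that $\Ric>0$ is not preserved in dimension four. Later, Gonz\'alez-\'Alvaro and Zarei~\cite{GZ1,GZ2} obtained homogeneous examples for intermediate curvature conditions, and for $\sec>0$ in dimensions $7$ and $13$. On spheres, homogeneous metrics never lose $\sec>0$, see \cite{DGZ}. The relation of Theorem~\ref{thmA} to the algebraic results of Richard and Seshadri~\cite{RS} on invariant cones is explained in Remark~\ref{rem:cones}.

The closest precursor of our construction is the work of Di Giovanni~\cite{DG}, who proved that many $\mathsf U(2)$-invariant Ricci flows on $\R^4$, some starting with $\sec\geq0$, converge to the Ricci-flat Taub--NUT metric. We break the symmetry of one of these flows. Let $X_1$ and $X_2$ generate the rotations, of period $2\pi$, of the two factors of $\R^4=\C\oplus\C$. For $0\leq\delta\leq\frac12$, deform the Euclidean metric $\gm_{\mathrm E}$ by setting
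\begin{equation}\label{eq:gdelta}
\gm_\delta^{-1}=\gm_{\mathrm E}^{-1}+K\otimes K,\qquad K=(1+\delta)X_1+(1-\delta)X_2.
\end{equation}
This is a Cheeger deformation~\cite{Che}, so $\gm_\delta$ has $\sec\geq0$. Let $\gm_\delta(t)$, $0\leq t<T_\delta$, be its maximal Ricci flow. Theorem~\ref{thmA} follows by implanting $\gm_\delta$ into $M$ and using:

\begin{mainthm}\label{thmB}
The supremum of $|\Ric|/\scal$ along the flow $\gm_\delta(t)$ tends to infinity as $\delta\searrow0$.
\end{mainthm}

Approaching a Ricci-flat metric makes the Weyl tensor large compared with $\scal$, but says nothing about $|\Ric|/\scal$. The picture behind Theorem~\ref{thmB}, which we neither prove nor use, is that for $\delta>0$ the Taub--NUT region drifts with speed of order $\delta$, as in the steady solitons of \cite{AC}. Then $\Ric$ has order $\delta$, while $\scal$ has order $\delta^2$.

The proof is by contradiction, assuming $|\Ric|\leq\Gamma\scal$. At the origin, the self-dual part of $\dd K^\flat$ has norm $2\sqrt2\,\delta$ at all times, and a Bernstein estimate shows that this prevents a bound $\scal\leq\Lambda/t$ from holding forever. However, this bound holds for $\delta=0$, hence for a long time if $\delta$ is small. While it holds, the flow collapses at large scales to a three-dimensional Ricci flow with $\sec\geq0$ and one puncture. Estimates in dimension three then improve the constant $\Lambda$, so the bound can never fail.

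Two natural questions are not settled here: whether $\mathcal R(M)$ itself is all of $\{\scal>0\}$, and whether Theorem~\ref{thmA} holds on every closed manifold of dimension $n\geq4$ that admits $\sec>0$.

Section~\ref{sec:prelim} collects general facts on Ricci flows and Killing fields. The metrics $\gm_\delta$, and the flow with $\delta=0$, are studied in Section~\ref{sec:model}. We prove Theorem~\ref{thmB} in Section~\ref{sec:B}, and Theorem~\ref{thmA} in Section~\ref{sec:A}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Ricci flow}
We write $R$ for the curvature operator, and $\square=\partial_t-\Delta$. Unless otherwise stated, Ricci flows are complete and have bounded curvature on compact time intervals. Such flows exist and are unique~\cite{Shi,CZ}, so they preserve isometries. Besides Shi's derivative estimates and the maximum principle, we use the following results.

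\begin{enumerate}[(R1)]
\item If $\Ric$ is bounded on a finite time interval $[0,T)$, the flow extends past $T$, see \cite{KMW}.
\item If $|R|\leq r^{-2}$ on $B_0(x,r)$ at $t=0$, and $|R|\leq L/t$ on $B_0(x,r)\times(0,T]$ with $L\geq1$, then $|R|(x,t)\leq e^{C(n)L}r^{-2}$ for $t\leq T$, see \cite[Cor.~3.2]{Chen}.
\item If $\Ric\leq L/t$, then $\dist_t\geq\dist_0-C(n)\sqrt{Lt}$, see \cite[Lemma~8.3]{Per}.
\item If all derivatives of the initial curvature are bounded, Perelman's entropy satisfies $\mu(\gm(t),\tau)\geq\mu(\gm(0),\tau+t)$, see \cite[Sec.~3]{Per} and \cite{CTY}.
\item Consider a possibly incomplete flow on $[t_1,t_2]$ with $R\succeq0$. If $B_{t_2}(x,r)$ is relatively compact and $\vol B_t(x,r)\geq vr^n$ for all $t$, then $\scal(x,t)\leq C(n,v)\big(r^{-2}+(t-t_1)^{-1}\big)$, see \cite[Cor.~11.6]{Per}.
\end{enumerate}

If $w$ is a bounded solution of $\square w=0$ for $t\geq t_1$, then $2(t-t_1)|\nabla w|^2+w^2$ is a subsolution, so $|\nabla w|\leq\sup|w|/\sqrt{2(t-t_1)}$. Applying Duhamel's formula to $\square\scal=2|\Ric|^2$, we see that if $0\leq\scal\leq2S$ and $|\Ric|\leq\Gamma\scal$ on $[t-1/S,t]$, then
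\begin{equation}\label{eq:gradscal}
|\nabla\scal|\leq C(\Gamma)\,S^{3/2}\quad\text{at time }t.
\end{equation}

We need continuous dependence on initial data in the following form.

\begin{lemma}\label{lem:transfer}
Let $(N,\bar\gm(t))$, $0\leq t\leq T$, be a Ricci flow, and let $(M_j,\gm_j)$ be complete, with uniformly bounded curvature. Suppose that, for any points $x_j\in M_j$, every subsequence has a further subsequence along which either
\begin{enumerate}[\rm (a)]
\item the curvature of $\gm_j$ tends to zero uniformly on $B(x_j,\rho)$, for each $\rho>0$; or
\item $(M_j,\gm_j,x_j)$ converges smoothly to $(N,\beta\,\bar\gm(0),x)$, for some $\beta\geq1$ and $x\in N$.
\end{enumerate}
Then, for large $j$, the flows $\gm_j(t)$ exist on $[0,T]$ with uniformly bounded curvature. In case {\rm (b)}, they converge locally smoothly to $\beta\,\bar\gm(t/\beta)$.
\end{lemma}

\begin{proof}
Suppose the flows have uniformly bounded curvature on intervals $[0,t_j]\subset[0,T]$. In case (a), (R2) gives $|R|(x_j,t_j)\to0$. In case (b), Shi's estimates and uniqueness give the stated convergence on these intervals. Since the $x_j$ are arbitrary, $\limsup_j\sup|R|(\cdot,t_j)\leq\Theta:=\sup|R_{\bar\gm}|$. Hence, for large $j$, the supremum of $|R|$ cannot reach $\Theta+1$ by time $T$.
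\end{proof}

\subsection{Killing fields in dimension four}
On an oriented $4$-manifold, write
\[
R=\begin{bmatrix}A&B\\ B^{\mathrm t}&A^-\end{bmatrix}\quad\text{on }\wedge^2=\wedge^+\oplus\wedge^-.
\]
Then $\operatorname{tr}A=\scal/4$ and $|B|\leq|\Ric|$. The condition $A\succeq0$ is preserved by Ricci flow, since the reaction term of $A$ is a positive multiple of $A^2+2A^\#+BB^{\mathrm t}$, see \cite{Ham86}.

Let $Y$ be a time-independent Killing field of a Ricci flow, and set $k=|Y|^2$ and $F=\dd Y^\flat$. We identify vectors and $1$-forms. Then $\dd k=-\iota_YF$ and $k|F|^2=|\iota_YF|^2+|Y\wedge F|^2$, so Bochner's formula gives
\begin{equation}\label{eq:k}
\Delta k=|F|^2-2\Ric(Y,Y),\qquad \square k=-|F|^2,\qquad \square\log k=-\frac{|Y\wedge F|^2}{k^2}.
\end{equation}
Moreover, $\nabla_VF=\pm2R(V\wedge Y)$ and $\iota_YF=2\iota_YF^+-\iota_Y{*F}$, whence
\begin{equation}\label{eq:Fplus}
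|\nabla F^+|\leq2(|A|+|\Ric|)\,|Y|,\qquad |\nabla k|\leq\sqrt2\,|Y||F^+|+|Y\wedge F|.
\end{equation}
The pair $(Y,\nabla Y)$ solves a linear ODE along geodesics. Thus, on a ball where the curvature and its derivatives are bounded, the values of $|Y|+|\nabla Y|$ at any two points are comparable, and they control all derivatives of $Y$. Local limits of such balls are taken after pulling back by the exponential map, so no injectivity radius bound is needed.

\begin{lemma}\label{lem:bernstein}
If $|Y|\leq1$ and $|A|+|\Ric|\leq L/t$ on $(0,T]$, with $L\geq1$, then
\[
|F^+|^2\leq16L\,(1-k)/t\quad\text{on }(0,T].
\]
\end{lemma}

\begin{proof}
Since $\partial_tY^\flat=-2\Ric(Y)=\Delta Y^\flat-\Ric(Y)$, both $Y^\flat$ and $F$ solve the Hodge heat equation. In an evolving orthonormal frame, this reads $\square F=2R(F)$. Hence $\square|F^+|^2\leq4(|A|+|B|)|F|^2$. Fix $t_2\leq T$, and let $t_1=t_2-t_2/(8L)$. On $[t_1,t_2]$, the bounded function $(t-t_1)|F^+|^2+2k$ is a subsolution by \eqref{eq:k}, so it is at most $2$.
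\end{proof}

\subsection{Punctured flows in dimension three}
The next lemma lets us use (R5) near a puncture without first removing the singularity. The cone argument in its proof goes back to Hamilton and Perelman, cf.~\cite[Sec.~11.4]{Per}.

\begin{lemma}\label{lem:3d}
Given $v,\kappa>0$, there is $\Lambda_1(v,\kappa)$ with the following property. Let $(N^3,h(t))$, $\frac12\leq t\leq1$, be an oriented incomplete Ricci flow with $\sec\geq0$. Suppose each $(N,h(t))$ is the complement of a point $o$ in a proper length space, and that $\vol B_t(x,r)/r^3$ is nonincreasing in $r$ and at least $v$, for all $x\in N$ and all $t$. Set $d=\dist_1(o,\cdot)$. If $\scal(y,1)\,d(y)^2\geq\kappa$, then $\scal(y,1)<\Lambda_1$.
\end{lemma}

\begin{proof}
By (R5), we have
\begin{equation}\label{eq:3dcurv}
\scal\leq C(v)(1+d^{-2})\quad\text{for }\tfrac34\leq t\leq1.
\end{equation}
If the lemma fails, there are thus such flows and points $y_j$ with $\scal(y_j,1)\,d(y_j)^2\geq\kappa$ and $d(y_j)\to0$. The functions $V_j(r)=\vol B_1(o,r)/r^3$ are monotone, with values in $[v,\frac{4\pi}3]$. By the pigeonhole principle, along a subsequence there are $r_j\to0$ such that $d(y_j)/r_j\to0$ and $V_j(\rho r_j)$ converges to the same constant $V$ for all $\rho>0$.

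Rescale parabolically by $r_j^{-2}$ at time $1$. By \eqref{eq:3dcurv} and the volume bounds, a subsequence converges to a proper pointed space, and the flows converge smoothly away from the base point. At the final time, the limit satisfies $\vol\{d<\rho\}=V\rho^3$, as well as the Laplacian comparison $\Delta d^2\leq6$ in the sense of distributions. The volume identity shows that $6-\Delta d^2$ annihilates all test functions of the form $\phi(d)$, so $\Delta d^2=6$. Thus $f=d^2/2$ is smooth, and Bochner's formula for $|\nabla f|^2=2f$ gives $\operatorname{Hess}f=h$.

It follows that $R(\cdot\wedge\nabla f)=0$. Differentiating $\Ric(\nabla f,\cdot)=0$ twice gives $(\Delta\Ric)(\nabla f,\nabla f)=2\scal$, and therefore $(\partial_t\Ric)(\nabla f,\nabla f)=2\scal$. The left side is nonpositive because $\Ric\geq0$ at earlier times. So the limit is flat at the final time. The level set $\{d=1\}$ is then a closed oriented surface of curvature $1$, and hence $V\geq\frac{4\pi}3$.

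Consequently $\vol B_1(y_j,r_j)/r_j^3\to\frac{4\pi}3$, and the same holds for all smaller radii. The balls $B_1(y_j,d(y_j)/2)$, rescaled to unit size, subconverge smoothly to a ball with $\sec\geq0$ and Euclidean volume. This ball is flat, contradicting $\scal(y_j,1)\,d(y_j)^2\geq\kappa$.
\end{proof}

\section{\texorpdfstring{Cheeger deformations of $\R^4$}{Cheeger deformations of Euclidean space}}\label{sec:model}

Give $\R^4=\C^2$ the orientation \emph{opposite} to the complex one. Denote its points by $z=(z_1,z_2)$, and its origin by $o$. From now on, $k=|K|^2$, $F=\dd K^\flat$, and $d=\dist_t(o,\cdot)$ are computed with respect to $\gm_\delta(t)$. At $t=0$, we have $d=|z|$ and $k=|K|_{\mathrm E}^2/(1+|K|_{\mathrm E}^2)$.

\subsection{Curvature and volume}

\begin{lemma}\label{lem:initial}
The metrics $\gm_\delta$ have $\sec\geq0$, $A\succ0$, and bounded derivatives of curvature. There are universal constants $c,C>0$ such that, for all $x$ and all $r\geq1$,
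\[
|R|\leq\frac{C}{1+|z|^2},\qquad \vol\{|z|\leq r\}\leq Cr^3,\qquad \vol B(x,r)\geq cr^3.
\]
\end{lemma}

\begin{proof}
The metric $\gm_\delta$ is the quotient of the flat space $\R^4\times\R$ by the flow of $(K,1)$. By O'Neill's formula, a plane $\Pi$ has curvature $3\omega(\Pi)^2$, where $\omega$ is the restriction to the horizontal space of
\[
\frac{(1+\delta)\,\dd x_1\wedge\dd x_2+(1-\delta)\,\dd x_3\wedge\dd x_4}{(1+|K|_{\mathrm E}^2)^{1/2}}.
\]
This gives $\sec\geq0$ and the curvature bounds. The horizontal space projects isomorphically onto $\R^4$, so $\omega$ is nondegenerate everywhere. Evaluating at $o$, we find $|\omega^-|>|\omega^+|$. The first Bianchi identity yields $R=3\,\omega\otimes\omega+\frac12(|\omega^-|^2-|\omega^+|^2)\,*$, so $A\succ0$.

The volume density of $\gm_\delta$ is $(1+|K|_{\mathrm E}^2)^{-1/2}$, which gives the upper volume bound. Since $\gm_\delta\leq\gm_{\mathrm E}$ and $k\leq1$, the ball $B(x,r)$ contains the Euclidean $\frac r2$-neighborhood of the arc traced by $x$ under the flow of $K$ in time $\frac12$. This neighborhood has Euclidean volume at least $cr^3(r+|x|)$, and the density on it is at least $c/(r+|x|)$.
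\end{proof}

\subsection{Preserved inequalities}
By (R2), on each compact subinterval of $[0,T_\delta)$,
\begin{equation}\label{eq:infinity}
|R|=O(|z|^{-2})\quad\text{and}\quad|\gm_\delta(t)-\gm_\delta|_{\gm_\delta}=O(|z|^{-2})\quad\text{as }|z|\to\infty.
\end{equation}
The flow is invariant under the torus $\T^2$ generated by $X_1,X_2$, and under complex conjugation. Hence the plane $\R^2\subset\C^2$ is totally geodesic and meets all orbits orthogonally. The orbits have area $4\pi^2|X_1\wedge X_2|\leq8\pi^2|X_1||K|$. By area comparison in $\R^2$,
\begin{equation}\label{eq:polar}
\vol B(x,r)\leq Cr^2\sup_{B(x,r)}|X_1||K|\quad\text{if }|R|\leq r^{-2}\text{ on }B(x,r).
\end{equation}

\begin{lemma}\label{lem:preserved}
Along $\gm_\delta(t)$, we have $\scal>0$, $A\succeq0$, $k\leq1$, and $|F^+|(o)=2\sqrt2\,\delta$. Moreover, $m=\langle K,X_1\rangle$ satisfies $0\leq m\leq1$ and
\begin{equation}\label{eq:twist}
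|K\wedge X_1|\,|K\wedge F|=|k\,\dd m-m\,\dd k|.
\end{equation}
\end{lemma}

\begin{proof}
The first three assertions follow from the maximum principle. At $o$, the endomorphism $\nabla K$ does not depend on the metric, and it rotates two orthogonal planes with speeds $1\pm\delta$. This gives $|F^+|(o)$.

On $\{z_1z_2\neq0\}$, set $w=m/k$ and $\ell=|K\wedge X_1|^2/k$. In local angle coordinates $\theta,\vartheta$ dual to $K,X_1$, the metric on the orbits is $k(\dd\theta+w\,\dd\vartheta)^2+\ell\,\dd\vartheta^2$. Thus $K\wedge F=k^2\,\dd\theta\wedge\dd w\wedge\dd\vartheta$, which proves \eqref{eq:twist}. The Gram matrix $P$ of $K,X_1$ satisfies $\square P=-\sum_i(\nabla_iP)P^{-1}(\nabla_iP)$, by polarizing \eqref{eq:k}. Its first row gives
\[
\square w=\big\langle\nabla\log(k/\ell),\nabla w\big\rangle.
\]
Initially, $w=(1+\delta)|z_1|^2/|K|_{\mathrm E}^2\in[0,1]$. On the two punctured axes, $w$ equals $0$ and $1/(1+\delta)$. Its limit values lie in $[0,1]$ at $o$, where the factors of $\C^2$ are orthogonal, and also at infinity, by \eqref{eq:infinity}. So $0\leq w\leq1$ by the maximum principle.
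\end{proof}

\subsection{The Hopf case}
Let $\delta=0$. The flow is then $\mathsf U(2)$-invariant, and converges to Taub--NUT by \cite{DG}. We need a rate, so we give a direct argument. Write
\[
\gm_0(t)=\dd s^2+a^2\sigma_3^2+b^2(\sigma_1^2+\sigma_2^2),\qquad u=a/b,
\]
where $s=d$, the $\sigma_i$ are the usual orthonormal coframe of the unit $3$-sphere, and $a=|K|$. Initially, $b=s$ and $a=s/\sqrt{1+s^2}$. Primes denote $\partial_s$, while $\partial_t$ is taken at a fixed point of $\R^4$. The flow equations are
\[
\partial_ta=a''+\frac{2a'b'}b-\frac{2u^3}b,\qquad
\partial_tb=b''+\frac{a'b'}a+\frac{b'^2+2u^2-4}b,
\]
and $[\partial_t,\partial_s]=-(a''/a+2b''/b)\,\partial_s$. Set
\[
p=u^2-a',\quad q=2-u-b',\quad \xi=a'-u^3,\quad \zeta=b'-1,\quad \alpha=2-q.
\]
The functions $p$ and $q$ vanish for Taub--NUT, and are used in \cite{DG}. The functions $\xi$ and $\zeta$ vanish for the initial metric.

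\begin{proposition}\label{prop:rectangle}
Along $\gm_0(t)$, we have $u\leq1$ and $p,q,\xi,\zeta\geq0$.
\end{proposition}

\begin{proof}
Work on a compact time interval. By \eqref{eq:infinity}, we have $a\to1$, $b/s\to1$, $a''=O(s^{-2})$, and $b''=O(s^{-1})$ as $s\to\infty$. Hence $u\to0$, $a'\to0$, and $b'\to1$. All five inequalities thus hold at infinity, as they do at $o$ and at $t=0$. The first one follows from $\square\log u=4(1-u^2)/b^2$.

Let $\mathcal L_1=\partial_t-\partial_s^2-(2b'/b-a'/a)\partial_s$ and $\mathcal L_2=\partial_t-\partial_s^2-(a'/a)\partial_s$. Differentiating the flow equations gives
\begin{align*}
b^2\mathcal L_1a'&=-2a'b'^2-6u^2a'+8u^3b',\\
b^2\mathcal L_2b'&=b'(4-b'^2-6u^2-a'^2/u^2)+4ua'.
\end{align*}
Combining these with the equation for $u$, we obtain
\begin{equation}\label{eq:system}
\begin{aligned}
b^2\mathcal L_1p&=2u^2(2+\alpha)\,q-(4u^2+2\alpha^2)\,p,\\
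b^2\mathcal L_2q&=\alpha(2+p/u^2)\,p-\alpha(2+\alpha)\,q,\\
b^2\mathcal L_1\xi&=3u^3(1-u^2)^2+u^3(22-12u^2+7\zeta)\,\zeta\\
&\qquad-\big(2b'^2+12u^2b'+6u^2(1-u^2)-3u\xi\big)\,\xi,\\
b^2\mathcal L_2\zeta&=3(1-u^2)^2+(2u-\xi/u^2)\,\xi-(b'^2+b'-3+6u^2+a'^2/u^2)\,\zeta.
\end{aligned}
\end{equation}
Let $-E(t)\leq0$ be the least of the infima of $p,q,\xi,\zeta$. Suppose $0<E\leq1$, and consider a point where one of these functions equals $-E$.

Near $o$, the right sides of \eqref{eq:system} are $8q-12p$, $4p-8q$, $10\zeta-14\xi$, and $2\xi-6\zeta$, up to nonnegative terms and small changes in the coefficients. So the function in question has positive time derivative. Away from $o$, both $a$ and $b$ are bounded below. Since $p+\xi=u^2(1-u)$, we have $\xi^2/u^2\leq2(1-u)^2+2E^2/u^2$. Also, $\alpha=1+u+\zeta\geq0$. Thus, by \eqref{eq:system}, the time derivative is at least $-CE$. It follows that $\frac{\dd}{\dd t}E\leq CE$ in the barrier sense, and so $E\equiv0$.
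\end{proof}

\begin{proposition}\label{prop:rate}
Along $\gm_0(t)$, we have $p\leq60\,a^2/t$ and $q\leq60\,b^2/t$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:rectangle}, $1+u\leq\alpha\leq2$. Set $Z=4/\alpha^2\in[1,4]$, and
\[
\varphi=\frac p{a^2},\qquad\chi=\frac{Z-1}{b^2},\qquad\psi=\frac{Z^2-1}{2b^2}=\chi+\tfrac12b^2\chi^2.
\]
These functions are nonnegative, smooth on $\R^4$, and vanish at infinity. Since $q\leq Z-1\leq b^2\psi$, it suffices to show that $\Phi(t)=\sup\max\{\varphi,\psi\}$ satisfies $\frac{\dd}{\dd t}\Phi\leq-\Phi^2/60$.

From \eqref{eq:system} and $\mathcal L_1a^2=-4u^4$, we get
\begin{equation}\label{eq:phi}
\partial_t\varphi=\varphi''+\Big(\frac{3a'}a+\frac{2b'}b\Big)\varphi'+\frac{2\alpha^2}{b^2}(\chi-\varphi).
\end{equation}
Suppose $\varphi=\Phi$ at a point other than $o$. As $b^2\varphi=p/u^2\leq1$, at that point
\[
b^2\chi=\sqrt{1+2b^2\psi}-1\leq\sqrt{1+2b^2\varphi}-1\leq b^2\varphi-\tfrac14b^4\varphi^2,
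\]
and hence $\partial_t\varphi\leq-\varphi^2/2$.

Suppose next that $\psi=\Phi$ at a point other than $o$. Using \eqref{eq:system}, $\mathcal L_2b^2=4u^2-8$, and $\psi'=0$, we find
\[
b^2\mathcal L_2\psi=-\frac{8Z(Z-1)}{b^2}+(8-4u^2)\psi+2Z^2u^2(2\varphi+b^2\varphi^2)-\frac{10\,b^2b'^2\psi^2}{Z^2}.
\]
Since $0\leq\varphi\leq\psi$, this implies
\[
\partial_t\psi\leq\frac{\psi^2}{Z^2}\Big(8(uZ)^2+2(uZ^2)^2-10\,b'^2-\frac{16Z^2}{(Z+1)^2}\Big).
\]
From $u\leq\alpha-1$, we have $uZ\leq1$ and $uZ^2\leq\frac{27}{16}$. So the bracket is at most $8+2(\frac{27}{16})^2-14<-\frac3{10}$, and $\partial_t\psi\leq-\psi^2/60$.

Finally, \eqref{eq:phi} forces $\varphi=\chi=\psi$ at $o$ for all $t$, and there it reads
\[
\partial_t\varphi=2\varphi''+4\chi''=2\varphi''+4\psi''-4\varphi^2.
\]
This is at most $-4\Phi^2$ if the supremum is attained at $o$.
\end{proof}

\begin{proposition}\label{prop:hopf}
Along $\gm_0(t)$, we have $|K|\geq d/(1+d)$. If $|\Ric|\leq\Gamma\scal$ along this flow, then $T_0=\infty$ and $\scal\leq\Lambda_0/t$ for some constant $\Lambda_0$.
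\end{proposition}

\begin{proof}
As $a'\leq u^2$ and $b'\geq1$, the function $1/a-1/b$ is nondecreasing, and it tends to $1$ at infinity. Thus $1/a\leq1+1/s$, which is the first assertion. Next, the scalar curvature is given by
\[
\frac{\scal}2=\frac{p'}a+\frac{2q'}b+\frac{(2+\alpha)q-2p}{b^2}+\frac{2\alpha p}{ab}.
\]
By Propositions~\ref{prop:rectangle} and \ref{prop:rate}, the function $f=p/a+2q/b$ satisfies
\begin{equation}\label{eq:scaldiv}
\scal\leq2f'+C/t,\qquad0\leq f\leq C\min\{1/b,\,b/t\}\leq C/\sqrt t.
\end{equation}
Let $S(t)=\sup\scal(\cdot,t)$, and consider a time $t$ at which $tS(t)=\max_{t'\leq t}t'S(t')\geq2$. By \eqref{eq:gradscal}, we have $\scal\geq S/2$ on a radial interval of length $c(\Gamma)S^{-1/2}$. Integrating \eqref{eq:scaldiv} over this interval bounds $tS(t)$ in terms of $\Gamma$. Then $T_0=\infty$ by (R1).
\end{proof}

\section{Ricci curvature outgrows scalar curvature}\label{sec:B}

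This section contains the proof of Theorem~\ref{thmB}. Fix $\Gamma\geq1$, $\Lambda\geq2$, and $t_0\geq1$, and set $L=(\Gamma+1)\Lambda$ and $\eta=1/(96\sqrt L)$. For $T<T_\delta$, we say that $\gm_\delta(t)$ is \emph{controlled up to time $T$} if the following hold on $\R^4\times(0,T]$:
\begin{enumerate}[(C1)]
\item $|\Ric|\leq\Gamma\scal$ and $\scal\leq\Lambda/t$;
\item $k\geq\frac12$ wherever $t\geq t_0$ and $d>\eta\sqrt t$.
\end{enumerate}
Since $A\succeq0$, (C1) implies $|A|+|\Ric|\leq L/t$. We will show that, for a suitable $\Lambda$, the bounds on $\scal$ and $k$ improve at large times.

\begin{notation*}
Until Section~\ref{subsec:end}, statements at time $t$ refer to flows controlled up to time $t$. Constants $c,C,D$ depend only on $L$ and on any parameters shown as subscripts. We write $o(1)$ for a quantity that tends to zero as $t\to\infty$, uniformly over these flows, with all parameters other than $\delta$ fixed.
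\end{notation*}

\subsection{Geometry of controlled flows}
We first show that curvature can only concentrate at $o$. The idea comes from the Gibbons--Hawking ansatz, in which $|Y|^{-2}$ is harmonic for a Killing field $Y$ with anti-self-dual derivative.

\begin{lemma}\label{lem:curv}
We have $|R|\leq C(t^{-1}+d^{-2})$.
\end{lemma}

\begin{proof}
Given $(x,t)$, let $r=\min\{d(x),\sqrt{t/(2L)}\}$. On $[t-r^2,t]$, we have $|A|+|\Ric|\leq r^{-2}$, so the metrics are uniformly equivalent. Suppose $r^2|R|(x,t)$ is unbounded over a sequence of flows and points. Maximize
\[
|R|(x',t')\,\min\big\{r-\dist_t(x,x'),\,(t'-t+r^2)^{1/2}\big\}^2
\]
over $B_t(x,r)\times[t-r^2,t]$, and rescale at the maximum point. By Shi's estimates, we obtain $\T^2$-invariant metrics and balls $B(x_j,\rho_j)\not\ni o$, with $\rho_j\to\infty$ and $|R|(x_j)=1$, on which $R$ and its derivatives are uniformly bounded. On these balls $A$ and $\Ric$ tend to zero, and so do their derivatives, by interpolation.

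Let $U,V$ be a basis of the Lie algebra of $\T^2$, orthonormal for the quadratic form $|Y|^2+|\nabla Y|^2$ at $x_j$. Since $U$ and $V$ commute, $[\nabla U,\nabla V]=\pm R(U\wedge V)$. Hence $[(\nabla U)^+,(\nabla V)^+]\to0$ in $\wedge^+\cong\mathfrak{so}(3)$. The bracket there is the cross product, so some unit combination $Y$ of $U,V$ has $(\nabla Y)^+(x_j)\to0$. By \eqref{eq:Fplus}, $(\nabla Y)^+\to0$ smoothly on $B(x_j,\rho)$, for each fixed $\rho$.

We claim that $|Y|$ is bounded away from zero on $B(x_j,\rho)$. Otherwise, along a sequence of points, $Y\to0$ while $\nabla Y$ tends to a nonzero anti-self-dual form, which is invertible. By the inverse function theorem, $Y$ has an isolated zero nearby. Such a zero is fixed by $\T^2$, so it is $o$. This is impossible, as $o\notin B(x_j,\rho_j)$.

Anti-self-dual forms $\omega$ satisfy $|\iota_Y\omega|^2=\frac12|Y|^2|\omega|^2$. So, by \eqref{eq:k}, the function $v=-\log|Y|^2$ satisfies $\Delta v+|\nabla v|^2\to0$ in $C^1(B(x_j,\rho))$. By Bochner's formula, $w=|\nabla v|^2$ satisfies
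\[
\Delta w+2\langle\nabla v,\nabla w\rangle\geq\tfrac12w^2-\varepsilon_j
\]
there, with $\varepsilon_j\to0$. The Cheng--Yau cutoff argument~\cite{CY} gives $\limsup_j\sup_{B(x_j,\rho/2)}w\leq C/\rho^2$. As $\rho$ is arbitrary, $\nabla v\to0$ on $B(x_j,1)$. Thus $\nabla Y\to0$ there, and hence $\nabla^2Y\to0$ and $|Y|\to1$ at $x_j$. This means that $R(\cdot\wedge Y)\to0$ at $x_j$. The forms $(e\wedge Y)^-$ span $\wedge^-$, and $A,B\to0$, so $A^-\to0$ as well. This contradicts $|R|(x_j)=1$.
\end{proof}

\begin{lemma}\label{lem:coarse}
For $t\geq1$, $0<\sigma\leq1$, and $\rho\geq D$, the following hold at time $t$.
\begin{enumerate}[\rm (i)]
\item On $\{|z|\geq D\sqrt t\}$, we have $|R|\leq C/|z|^2$, $1-k\leq Ct/|z|^2$, and $\frac12\gm_\delta\leq\gm_\delta(t')\leq2\gm_\delta$ for all $t'\leq t$.
\item $\vol B(x,\sigma\sqrt t)\geq c\,\sigma^4t^{3/2}$ for all $x$, and $\vol\{|z|\leq\rho\sqrt t\}\leq C\rho^3t^{3/2}$.
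\item $|z|-C\sqrt t\leq d\leq2|z|+C\sqrt t$.
\item $|X_1|,|X_2|\leq2\rho\sqrt t$ on $\{|z|\leq\rho\sqrt t\}$.
\item $\vol B(o,\sigma\sqrt t)\leq C\sigma^2t^{3/2}$.
\item If $d(x)\geq\sigma\sqrt t$ and $\varepsilon<\sigma/4$, the points of $B(x,\rho\sqrt t)$ joined to $x$ by a minimizing geodesic that meets $B(o,\varepsilon\sqrt t)$ form a set of volume at most $C_{\sigma,\rho}\,\varepsilon\,t^{3/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The lower bound in (iii) holds at all times, by (R3). So, for large $D$, Lemma~\ref{lem:curv} gives $|R|\leq C/t'$ on $B_0(z,c|z|)$ at all times $t'\leq t$. Then (R2) and Lemma~\ref{lem:initial} give $|R|(z,t')\leq C/|z|^2$. Integrate in time, and enlarge $D$.

(ii) The upper bound holds because $\scal>0$. By Lemma~\ref{lem:initial} and the Li--Yau estimate~\cite{LY}, the heat kernel of the fixed metric $\gm_\delta$ is at most $C\tau^{-3/2}$ at times $\tau\geq1$. By \cite[Thm.~2.2.3]{Dav}, this implies
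\[
\int w^2\log w^2\leq2\tau\int|\nabla w|^2-\tfrac32\log\tau+C\quad\text{whenever }\int w^2=1.
\]
Thus $\mu(\gm_\delta,\tau)\geq-\frac12\log\tau-C$, and (R4) gives $\mu(\gm_\delta(t),t)\geq-\frac12\log t-C$. On the other hand, testing with a cutoff function and using $|\Ric|\leq L/t$ gives $\mu(\gm_\delta(t),t)\leq\log\big(t^{-2}\vol B(x,\sqrt t)\big)+C$. This proves the case $\sigma=1$, and Bishop--Gromov gives the rest.

(iii) By (R3), balls of radius $\sqrt t$ centered in $\Omega=\{|z|\leq D\sqrt t\}$ lie in $\{|z|\leq C\sqrt t\}$. By (ii), at most $C$ of them are pairwise disjoint. Since $\Omega$ is connected, $d\leq C\sqrt t$ on $\Omega$. Outside $\Omega$, use radial segments and (i).

(iv) The functions $|X_i|^2$ are subsolutions, by \eqref{eq:k}. Apply the maximum principle on $\{|z|\leq\rho\sqrt t\}\times[0,t]$, using (i) on the boundary.

(v) Choose $y$ with $d(y)=\sigma\sqrt t$. Lemma~\ref{lem:curv}, \eqref{eq:polar}, and (iv) give $\vol B(y,c\sigma\sqrt t)\leq C\sigma^2t^{3/2}$. Now apply Bishop--Gromov at $y$.

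(vi) We argue as in \cite[Sec.~3]{CC}. Just before entering $B(o,\varepsilon\sqrt t)$, such a geodesic travels a length $\varepsilon\sqrt t$ inside $B(o,2\varepsilon\sqrt t)$, at distance at least $\sigma\sqrt t/2$ from $x$. In polar coordinates at $x$, the volume density at its later points is at most $C_{\sigma,\rho}$ times the density on that stretch, by Bishop's inequality. So the set has volume at most $C_{\sigma,\rho}\,\varepsilon^{-1}\vol B(o,2\varepsilon\sqrt t)$, and (v) applies.
\end{proof}

\subsection{The Killing field becomes parallel}

\begin{lemma}\label{lem:twist}
Fix $0<\sigma\leq1$. On $\{d\geq\sigma\sqrt t\}$, we have $\sqrt t\,|K\wedge F|=o(1)$ and, for all sufficiently large $t$,
\[
|\nabla k|\leq6\sqrt{L/t}\qquad\text{and}\qquad k\geq\tfrac14.
\]
\end{lemma}

\begin{proof}
Take any sequence of flows, times $t\to\infty$, and points $x$ with $d(x)\geq\sigma\sqrt t$. Let $J=|X_1|+\sqrt t\,|\nabla X_1|$ at $x$. By Lemma~\ref{lem:curv} and Shi's estimates, the metrics $\gm_\delta(t)/t$ have bounded curvature, with all derivatives, on a ball of fixed radius about $x$. On this ball, $|X_1|\leq C_\sigma J$. Comparing \eqref{eq:polar} with Lemma~\ref{lem:coarse}~(ii) gives $J\geq c_\sigma\sqrt t\to\infty$.

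In a local limit of these rescaled metrics, the fields $\sqrt t\,K$ and $\sqrt t\,X_1/J$ subconverge to Killing fields $K_\infty$ and $X_\infty\not\equiv0$. Their inner product is $\lim m/J=0$, by Lemma~\ref{lem:preserved}. So \eqref{eq:twist} becomes $|K_\infty||X_\infty||K_\infty\wedge F_\infty|=0$. As $X_\infty\neq0$ on a dense set, $K_\infty\wedge F_\infty=0$. This proves the first assertion. The gradient bound follows from \eqref{eq:Fplus} and Lemma~\ref{lem:bernstein}.

By (C2), it remains to bound $k(x)$ when $\sigma\sqrt t\leq d(x)\leq\eta\sqrt t$. Choose $y$ with $d(y)=2\eta\sqrt t$, so that $k\geq\frac12$ on $B(y,\eta\sqrt t)$. By Lemma~\ref{lem:coarse}~(ii) and (vi), there is $\varepsilon=\varepsilon(L,\sigma)>0$ such that some point of this ball is joined to $x$ by a minimizing geodesic in $\{d\geq\varepsilon\sqrt t\}$. Its length is at most $4\eta\sqrt t$. The gradient bound, with $\varepsilon$ in place of $\sigma$, gives $k(x)\geq\frac12-24\eta\sqrt L=\frac14$ for large $t$.
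\end{proof}

\begin{proposition}\label{prop:parallel}
For each $\sigma>0$, we have $1-k=o(1)$ on $\{d\geq\sigma\sqrt t\}$. Moreover, $\delta\sqrt t=o(1)$.
\end{proposition}

\begin{proof}
Fix $0<\theta<\frac12$. Choose a smooth function $\Psi\geq0$ on $[0,1]$ that vanishes precisely on $[e^{-\theta},1]$, and that is a convex nondecreasing function of $-\log k$ for $k\geq\frac14$. By \eqref{eq:k},
\[
\square\Psi(k)\leq C_\theta|F|^2\ \text{ everywhere},\qquad\square\Psi(k)\leq C_\theta|K\wedge F|^2\ \text{ where }k\geq\tfrac14.
\]
By Lemma~\ref{lem:coarse}~(i) and (ii), $\Psi(k)$ has compact support, of volume at most $C_\theta t^{3/2}$.

Let $0<\varepsilon\leq\frac12$. Take a cutoff function $\phi$ equal to $1$ on $B(o,\varepsilon\sqrt t)$ and to $0$ outside $B(o,2\varepsilon\sqrt t)$, with $|\nabla\phi|\leq1/(\varepsilon\sqrt t)$. For large $t$, \eqref{eq:k}, Lemma~\ref{lem:twist}, and Lemma~\ref{lem:coarse}~(v) give
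\[
\int_{B(o,\varepsilon\sqrt t)}|F|^2\leq\int|\nabla\phi||\nabla k|+2\int\phi\,|\Ric|\leq C\varepsilon\sqrt t.
\]
Set $I(t)=\int\Psi(k)\,\dd\!\vol$. Using $\scal>0$, and Lemma~\ref{lem:twist} outside $B(o,\varepsilon\sqrt t)$, we get
\[
\frac{\dd I}{\dd t}\leq\int\square\Psi(k)\leq C_\theta\big(\varepsilon+o(1)\big)\sqrt t.
\]
Integrate from a large fixed time $t_1$, at which $I\leq C_\theta t_1^{3/2}$. As $\varepsilon$ is arbitrary, $t^{-3/2}I(t)=o(1)$. If $k\leq e^{-2\theta}$ at a point of $\{d\geq\sigma\sqrt t\}$ with $t$ large, then the gradient bound and Lemma~\ref{lem:coarse}~(ii) would give $I(t)\geq c_{\theta,\sigma}t^{3/2}$. Since $\theta$ is arbitrary, the first assertion follows.

By Lemma~\ref{lem:bernstein}, we now have $\sqrt t\,|F^+|=o(1)$ where $d=\sigma\sqrt t$. By \eqref{eq:Fplus}, $|\nabla F^+|\leq2L/t$ everywhere. Hence $2\sqrt2\,\delta\sqrt t=\sqrt t\,|F^+|(o)\leq2L\sigma+o(1)$, for every $\sigma>0$.
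\end{proof}

\subsection{The collapsed limit}

\begin{proposition}\label{prop:improve}
There is $\Lambda_2$, depending only on $\Gamma$, with the following property. If $\Lambda\geq\Lambda_2$ and $T$ is sufficiently large in terms of $\Gamma,\Lambda,t_0$, then every flow controlled up to time $T$ satisfies $\scal(\cdot,T)\leq\Lambda/(2T)$.
\end{proposition}

\begin{proof}
Suppose the inequality fails for a sequence of flows, controlled up to times $T\to\infty$. Consider the rescaled flows $\gm_\delta(Tt)/T$, $\frac12\leq t\leq1$. The metrics of each such flow are uniformly equivalent, and Lemma~\ref{lem:curv} bounds their curvature, with all derivatives, on each annulus $\{\sigma\sqrt T\leq d\leq\rho\sqrt T\}$.

The Hopf field $H=X_1+X_2$ generates a circle action that is free away from $o$. On these annuli, $|H-K|=\delta|X_1-X_2|\to0$ before rescaling, by Lemma~\ref{lem:coarse}~(iii), (iv) and Proposition~\ref{prop:parallel}. So $\sqrt T\,H$ and $\sqrt T\,K$ have the same limit in any local limit of the rescaled flows. This limit satisfies $k\equiv1$ and $K\wedge F=0$, so it is a parallel unit field.

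Therefore, the rescaled quotient metrics on $(\R^4\setminus\{o\})/S^1$ have bounded curvature, with all derivatives, on the annuli, and they solve the Ricci flow up to errors that tend to zero. Before rescaling, the circle orbits have length $2\pi|H|\to2\pi$. So volumes in the rescaled quotient are asymptotic to $(2\pi T^{3/2})^{-1}$ times the original volumes. By Lemma~\ref{lem:coarse}~(ii), the quotients do not collapse. A subsequence thus converges to an oriented Ricci flow $(N^3,h(t))$, $\frac12\leq t\leq1$, each time slice of which is the complement of $o$ in a proper length space.

We check the remaining hypotheses of Lemma~\ref{lem:3d}. For a product $N^3\times\R$, the block $A$ is half the curvature operator of $N$. So $A\succeq0$ implies that $h(t)$ has $\sec\geq0$. Passing to the limit in Lemma~\ref{lem:coarse}~(vi) and letting $\varepsilon\to0$, we see that each $x\in N$ is joined to almost every point by a minimizing geodesic that avoids $o$. Hence the usual proof of the Bishop--Gromov inequality applies, and $\vol B_t(x,r)/r^3$ is nonincreasing. By Lemma~\ref{lem:coarse}~(i) and (iii), and Lemma~\ref{lem:initial}, its limit as $r\to\infty$ is at least a \emph{universal} constant $v>0$.

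Let $S=\Lambda/T$. By assumption, $\scal>S/2$ at some point at time $T$. This point has $d\leq C\sqrt T$, by Lemma~\ref{lem:coarse}~(i) and (iii). By \eqref{eq:gradscal}, we have $\scal\geq S/4$ on a ball about it of radius $2c_1S^{-1/2}$, where $c_1$ depends only on $\Gamma$. This ball contains a point with $d\geq c_1S^{-1/2}$. In the limit, we obtain $y\in N$ with
\[
\scal(y,1)\geq\Lambda/4\qquad\text{and}\qquad\scal(y,1)\,d(y)^2\geq c_1^2/4.
\]
This contradicts Lemma~\ref{lem:3d} if $\Lambda\geq\Lambda_2:=4\Lambda_1(v,c_1^2/4)$.
\end{proof}

\subsection{Conclusion of the argument}\label{subsec:end}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Suppose that $|\Ric|\leq\Gamma\scal$ along $\gm_{\delta_j}(t)$, for some $\Gamma\geq1$ and some sequence $\delta_j\searrow0$. By Lemma~\ref{lem:initial}, we may apply Lemma~\ref{lem:transfer} to the metrics $\gm_{\delta_j}$, with $\bar\gm(t)=\gm_0(t)$. So the same inequality holds along $\gm_0(t)$, and Proposition~\ref{prop:hopf} applies. Fix $\Lambda=\max\{2,2\Lambda_0,\Lambda_2\}$, which determines $L$ and $\eta$. Fix $t_0\geq1$ so that $\gm_0(t)$ has $k\geq\frac34$ wherever $d\geq\eta\sqrt{t_0}/2$.

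Let $\tau_j$ be the supremum of the times up to which $\gm_{\delta_j}(t)$ is controlled. On any compact time interval, $\gm_{\delta_j}(t)\to\gm_0(t)$ locally smoothly, with uniformly bounded curvature. In particular, \eqref{eq:infinity} holds uniformly in $j$. Hence $\tau_j\to\infty$. On the other hand, Lemma~\ref{lem:bernstein} at $o$ gives $8\delta_j^2\leq16L/t$ for $t<\tau_j$, so each $\tau_j$ is finite. By (R1), $\tau_j<T_{\delta_j}$, and the flow is controlled up to time $\tau_j$.

For large $j$, Propositions~\ref{prop:parallel} and \ref{prop:improve} show that, at $t=\tau_j$, we have $\scal\leq\Lambda/(2t)$ everywhere and $k\geq\frac34$ on $\{d\geq\eta\sqrt t/2\}$. So the flow remains controlled slightly beyond $\tau_j$, a contradiction.
\end{proof}

\section{Positive turns arbitrarily negative}\label{sec:A}

We now transplant these flows to closed manifolds. Fix $\delta$, regard $K$ as a vector field on $\R^n=\R^4\times\R^{n-4}$, and let $\bar\gm(t)$ be the product of $\gm_\delta(t)$ with the flat metric. Recall that Cheeger deformations preserve $\sec>0$. On $S^n$, one can simply deform round spheres of large radius along $K$, as in \eqref{eq:gdelta}. On projective spaces, we confine the deformation to the tip of a long neck, and close the neck with a variant of Cheeger's construction~\cite{Che}.

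\begin{proposition}\label{prop:implant}
Each manifold $M^n$ in Theorem~\ref{thmA} carries a sequence of metrics with $\sec>0$ that satisfies the hypotheses of Lemma~\ref{lem:transfer}, and converges to $(\R^n,\bar\gm(0))$ at suitable base points.
\end{proposition}

\begin{proof}
Since $S^n$ covers $\R P^n$, it suffices to treat projective spaces. Write $M=D^n\cup(\G\times_{\mathsf K}D^l)$, with principal orbit $\G/\mathsf H=S^{n-1}$. Here $\G$ is $\mathsf{SO}(n)$, $\mathsf{SU}(m)$, $\mathsf{Sp}(m)$, or $\mathsf{Spin}(9)$, and $l=1,2,4,8$, respectively. Let $h_0$ be the unit round metric on $S^{n-1}$. Scale a bi-invariant metric $Q$ on $\G$ so that the induced normal homogeneous metric satisfies $h_1\geq h_0$. This metric has $\sec>0$, see \cite{Ber}. Equivalently, $Q$ has positive curvature on all planes in $\mathfrak h^\perp$. For $0<x<1$, the metrics $h_x=((1-x)h_0^{-1}+xh_1^{-1})^{-1}$ are Cheeger deformations of round metrics, so they too have $\sec>0$.

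\smallskip\noindent\emph{The neck.}
Let $\theta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Given $\lambda\geq1$, define metrics $\gamma_\rho$, $\rho>0$, on $S^{n-1}$ by
\[
\gamma_\rho^{-1}=\rho^{-2}\,h_{\theta(\rho-3)}^{-1}+\lambda\big(1-\theta(\rho-2)\big)\,K\otimes K.
\]
They have $\sec>0$, and $\partial_\rho\gamma_\rho$ is positive-definite. Fix a smooth odd function $f_0$, concave on $[0,\infty)$, with $f_0'(0)=1$ and $f_0\equiv1$ on $[2,\infty)$. For $P\geq1$ and $0<\varepsilon\leq1/(2P)$, set
\[
f(r)=(1-\varepsilon)f_0(r)+P^{-1}\operatorname{arsinh}(P\varepsilon r).
\]
The metrics $\gm_f=\dd r^2+f^2h_0$ on $\R^n$ have $\sec>0$ and uniformly bounded geometry. Where $f\leq2$, the metric $\dd r^2+\gamma_{f(r)}$ is a Cheeger deformation of $\gm_f$, so it has $\sec>0$.

Where $2\leq f\leq5$, we have $0<f'\leq\varepsilon$ and $f''\leq-\frac P2f'^2$. Any plane is spanned by $U\cos\vartheta+\partial_r\sin\vartheta$ and $V$, with $U,V$ orthonormal and tangent to $S^{n-1}$. By the Gauss, Codazzi, and Riccati equations, its curvature is at least
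\[
(c_\lambda-C_\lambda f'^2)\cos^2\vartheta-C_\lambda f'\,|\cos\vartheta\sin\vartheta|+(c_\lambda P-C_\lambda)f'^2\sin^2\vartheta.
\]
This is positive if we choose first $P$ large, and then $\varepsilon$ small, depending on $\lambda$.

\smallskip\noindent\emph{Closing the neck.}
For a large $r_*$, modify $f$ beyond the point where $f=6$, so that it is even about $r_*$, and $-1\leq f''<0$ from that point up to $r_*$. Let $e(r)=\frac{2r_*}\pi\cos\frac{\pi r}{2r_*}$. The metric $\dd r^2+f^2Q+e^2\gm_{S^{l-1}}$ is smooth on $\G\times D^l$, where $D^l$ corresponds to $f\geq5$. Its curvature operator is block diagonal. The block on $\wedge^2\mathfrak g$ is $(R_Q-f'^2)/f^2$, and the other blocks are the positive scalars
\[
-\frac{f''}f,\qquad-\frac{f'e'}{fe},\qquad-\frac{e''}e,\qquad\frac{1-e'^2}{e^2}.
\]
Vectors horizontal for the $\mathsf K$-action have their $\mathfrak g$-components in $\mathfrak h^\perp$. So, for small $\varepsilon$, the quotient $\G\times_{\mathsf K}D^l$ has $\sec>0$. The inverse metric on its principal orbits is $f^{-2}h_1^{-1}+e^{-2}\nu$, for a fixed positive-semidefinite tensor $\nu$.

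Endow $M$ with the metric $\dd r^2+\big(\gamma_f^{-1}+\theta(f-4)\,e^{-2}\nu\big)^{-1}$, $0<r<r_*$. It is the above quotient where $f\geq5$. On $\{f\leq5\}$, it converges smoothly to $\dd r^2+\gamma_f$ as $r_*\to\infty$. Thus it is smooth and has $\sec>0$ for large $r_*$. Let $\hat\gm_\lambda$ be $\lambda$ times this metric.

\smallskip\noindent\emph{Limits.}
For fixed $\lambda$ and $P$, the curvature on $\{2\leq f\leq5\}$ approaches that of the products $\dd r^2+\gamma_\rho$ as $\varepsilon\to0$ and $r_*\to\infty$. Choose $\varepsilon$ small and then $r_*$ large accordingly. By O'Neill's formula, $\hat\gm_\lambda$ satisfies
\[
|R|\leq\frac C\lambda+\frac C{1+\lambda|K|_{\gm_f}^2}\ \text{ on }\{f\leq3\},\qquad|R|\leq\frac C\lambda\ \text{ elsewhere},
\]
with $C$ independent of $\lambda$. The function $\sqrt\lambda\,|K|_{\gm_f}$ is $K$-invariant, and hence uniformly Lipschitz for $\hat\gm_\lambda$ on $\{f\leq4\}$. So, as $\lambda\to\infty$, alternative (a) of Lemma~\ref{lem:transfer} holds unless, along a subsequence, the base points stay at bounded distance from $\{K=0,\,f\leq3\}$. In that case, a subsequence converges to $\R^n$ with inverse metric $\gm_{\mathrm E}^{-1}+\tau K\otimes K$, for some $\tau\in[0,1]$. This is flat if $\tau=0$, and isometric to $\tau^{-1}\bar\gm(0)$ otherwise. At the center of $D^n$, we have $\tau=1$.
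\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By Theorem~\ref{thmB}, we can choose $\delta$ and $T<T_\delta$ so that $|\Ric|/\scal$ is as large as we wish at some point of $\bar\gm(T)$. Proposition~\ref{prop:implant} and Lemma~\ref{lem:transfer} then show that $|\Ric|/\scal$ is unbounded on $\mathcal R(M)$. Since the eigenvalues of $\Ric$ add up to $\scal>0$, this proves (i).

We claim that $|W|/\scal$ is also unbounded on $\mathcal R(M)$, where $W$ is the Weyl tensor. We argue as in \cite{Kno,Cao}. If $|W|\leq C\scal$ on $\mathcal R(M)$, then $w=|\Ric|^2/\scal^2$ satisfies
\begin{align*}
\square w-2\langle\nabla\log\scal,\nabla w\rangle
&\leq\frac4{\scal^3}\Big(\scal\sum R_{ikjl}\Ric_{ij}\Ric_{kl}-|\Ric|^4\Big)\\
&\leq4\scal\,w\,\big(C'(1+\sqrt w)-w\big)
\end{align*}
along every flow on $M$ starting with $\sec>0$. As $w\leq1$ initially, the maximum principle bounds $w$ uniformly, contradicting (i).

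Let $\mathcal C$ be the closed convex hull of $\mathcal R(M)$. It is an $\mathsf O(n)$-invariant cone contained in $\{\scal\geq0\}$. As in \cite{RS}, the cone $\mathcal C_0=\mathcal C\cap\{\scal=0\}$ is a linear subspace, because each of its elements has $\mathsf O(n)$-average zero. Let $\mathcal U$ be its orthogonal complement in $\{\scal=0\}$. The $\mathcal U$-component of $R\in\mathcal C$ is bounded by a fixed multiple of $\scal(R)$. Indeed, otherwise we could subtract the $\mathcal C_0$-components, normalize, and pass to a limit, obtaining a nonzero element of $\mathcal U\cap\mathcal C_0$.

The hyperplane $\{\scal=0\}$ is the sum of two inequivalent irreducible representations, the traceless Ricci part and the Weyl part. We have shown that neither is contained in $\mathcal U$. So $\mathcal U=0$ and $\mathcal C=\{\scal\geq0\}$. A convex set contains the interior of its closure, and $\mathcal R(M)\subset\{\scal>0\}$. This proves (ii).
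\end{proof}

\begin{remark}\label{rem:cones}
Richard and Seshadri~\cite{RS} proved that, in even dimensions $n\geq4$, the only proper closed convex $\mathsf O(n)$-invariant cone that contains $\{\sec\geq0\}$ and is preserved by Hamilton's ODE is $\{\scal\geq0\}$. The odd-dimensional case is posed as a question in \cite[Sec.~4]{Ri}. By Hamilton's maximum principle, Theorem~\ref{thmA}~(ii) implies this statement for all $n\geq4$. The algebraic statement does not give Theorem~\ref{thmA}, since the convex hull of $\mathcal R(M)$ is not known in advance to be preserved by the ODE.
\end{remark}

\end{document}
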